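\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\title{Gradient Estimates for the Conductivity Problem\\ with Infinitely Many Inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\done}{\hfill$\square$\medskip}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $D=\bigcup_i D_i$ be a locally finite union, possibly empty, of bounded domains in $\R^n$, $n\ge2$, with $C^{2,\alpha}$ boundaries and disjoint closures. Let $a(x)$ be a symmetric matrix function, equal to $I$ in $D$. On each bounded set, $a$ is assumed to be uniformly elliptic and piecewise $C^\alpha$, with jumps on $\partial D$ and on finitely many further $C^{1,\alpha}$ hypersurfaces, all mutually disjoint. None of this is assumed to hold uniformly in $\R^n$. For an open set $\Omega$ we consider solutions $u\in H^1_{loc}(\Omega)$ of
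\begin{equation}\label{eq}
\left\{\begin{aligned}
&\dv(a\nabla u)=0&&\text{in }\Omega\setminus\overline D,\\
&\nabla u=0&&\text{in }\Omega\cap D,\\
&\int_{\partial D_i}a\nabla u\cdot\nu\big|_+=0&&\text{whenever }\overline D_i\subset\Omega .
\end{aligned}\right.
\end{equation}
The $D_i$ are perfect conductors, and inclusions of finite conductivity are described by $a$. We call an $H^1_{loc}$ function \emph{admissible} if its gradient vanishes in $D$, and we write
$$\Gamma(u,v):=a\nabla u\cdot\nabla v,\qquad \Gamma(u):=\Gamma(u,u).$$

The study of $\nabla u$ between closely spaced inclusions goes back to the work of Babu\v{s}ka, Andersson, Smith and Levin \cite{BASL} on fiber composites. For bounded contrast, Li and Vogelius \cite{LV} and Li and Nirenberg \cite{LN} bounded the gradient independently of the distances between the inclusions. For two strictly convex perfect conductors at distance $\varepsilon$, Bao, Li and Yin \cite{BLY} found the optimal blow-up rate $(\varepsilon\rho_n(\varepsilon))^{-1}$, where
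$$\rho_2(\varepsilon)=\varepsilon^{-1/2},\qquad \rho_3(\varepsilon)=|\ln\varepsilon|,\qquad \rho_n(\varepsilon)=1\quad\text{for }n\ge4$$
is the order of the conductance of the gap. See \cite{AKL,Y} for $n=2$, \cite{BLY2} for several inclusions, and \cite{DY} for a survey. In these estimates the number of inclusions is fixed.

An actual composite contains a very large number of irregularly placed inclusions, and some of its gaps are extremely narrow. One would like to know whether the field in a given gap stays bounded as the number of inclusions tends to infinity, and what its limit is.

Estimates of this kind are known for periodic media \cite{AL,LN,LD}, for uniformly elliptic random media \cite{AS,GNO}, and for uniformly separated rigid particles \cite{DG}. For degenerate ergodic coefficients with $\E|a|^p+\E|a^{-1}|^q<\infty$, Bella, Fehrman and Otto \cite{BFO} proved large-scale regularity and a Liouville theorem when $1/p+1/q\le 2/n$. Bella and Sch\"affner \cite{BS} proved local boundedness of solutions and uniform sublinearity of the corrector when $1/p+1/q<2/(n-1)$. For $n\ge3$ this range is essentially sharp for such statements; see also \cite{BCKW}. Armstrong and Kuusi \cite{AK} treat high contrast under quantitative mixing assumptions. On the other hand, homogenization in the weak sense needs only $p=q=1$, or a first moment of the gap conductances in the case of perfect conductors. See Zhikov's results in \cite{JKO}, and \cite{GG}.

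In this paper we show that first moments already give the gradient estimate, in every dimension and without any mixing. Let the medium $(D,a)$ be random, with a law that is invariant and ergodic under translations. We assume:
\begin{itemize}
\item[(H1)] $\E\mu_-<\infty$, where $\mu_-:=|a^{-1}|$.
\item[(H2)] There is a locally Lipschitz admissible map $\Xi:\R^n\to\R^n$ with stationary gradient such that $|\Xi(x)-x|=o(|x|)$ as $|x|\to\infty$ and $\E\mu_+<\infty$, where $\mu_+:=\sum_i\Gamma(\Xi_i)$.
\end{itemize}
If $D=\emptyset$ we take $\Xi(x)=x$, and the two conditions read $\E(|a|+|a^{-1}|)<\infty$.

\begin{thm}\label{t1}
Assume (H1) and (H2). Almost surely, for every $r>0$ there are finite constants $C$ and $R_0$, depending only on $r$ and the realization, such that for $R\ge R_0$ every bounded solution of (\ref{eq}) in $B_R$ satisfies
\begin{equation}\label{main}
\|\nabla u\|_{L^\infty(B_r)}\le \frac CR\,\|u\|_{L^\infty(B_R)} .
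\end{equation}
\end{thm}

After lengths are divided by $R$, the ball $B_R$ is a specimen of unit size with about $R^n$ inclusions, and $R\nabla u$ is the field in it. So (\ref{main}) is independent of the number of inclusions.

To describe the limit of the field we use the harmonic coordinates $\Psi=(\Psi_1,\dots,\Psi_n)$, constructed in the Appendix. They solve (\ref{eq}) in $\R^n$, $\Psi(0)=0$, and $\nabla\Psi$ is stationary with mean $I$. The effective conductivity $\bar A_{il}:=\E\,\Gamma(\Psi_i,\Psi_l)$ is finite and positive definite.

\begin{thm}\label{t2}
Under the same assumptions, the following hold almost surely.
\begin{enumerate}
\item Let $R\to\infty$ along a sequence, and let $u_R$ solve (\ref{eq}) in $B_R$ with $|u_R|\le1$. Then a subsequence of $u_R(R\,\cdot)$ converges in $L^1_{loc}(B_1)$ to a solution of $\dv(\bar A\nabla\bar u)=0$. Along any such subsequence,
\begin{equation}\label{limit}
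u_R(0)\to\bar u(0),\qquad R\,\nabla u_R\to\sum_i\partial_i\bar u(0)\nabla\Psi_i\quad\text{in }L^\infty_{loc}(\R^n).
\end{equation}
\item Let $\Omega\ni0$ be a bounded Lipschitz domain and $\varphi\in C^1_c(\R^n)$. Let $u_R$ minimize the energy among admissible functions equal to $\varphi(\Xi/R)$ outside $R\Omega$. Then (\ref{limit}) holds as $R\to\infty$, where $\dv(\bar A\nabla\bar u)=0$ in $\Omega$ and $\bar u=\varphi$ on $\partial\Omega$.
\item Every solution of (\ref{eq}) in $\R^n$ with $|u(x)|\le C(1+|x|)$ has the form $c+\xi\cdot\Psi$.
\end{enumerate}
\end{thm}

\begin{rem}
To our knowledge these results are new for $n\ge3$ even when $D=\emptyset$. The exponent $1$ in (H2) cannot be lowered, see Section 2. The first limit in (\ref{limit}) expresses the almost sure convergence of the exit law of the associated diffusion. The corresponding first moment problem for random walks is discussed in \cite{Bi}.
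\end{rem}

\begin{rem}
We obtain no moment bounds for $C$ and $R_0$. The right side of (\ref{main}) contains the supremum of $u$, whereas \cite{GNO,BFO} use the energy. The proof relies on the maximum principle and does not cover elasticity.
\end{rem}

Here is what the theorems give in the geometry of \cite{BLY}. Put $\varepsilon_{il}:=\dist(D_i,D_l)$.

\begin{thm}\label{t3}
Let $a=I$, and let the $D_i$ be convex, with principal curvatures at least $\kappa_0$ and $\|\partial D_i\|_{C^{2,\alpha}}\le1/\kappa_0$. Suppose that
\begin{equation}\label{gap}
\E\sum\rho_n(\varepsilon_{il})<\infty ,
\end{equation}
the sum being over $i\ne l$ with $D_i\cap B_1\neq\emptyset$ and $\varepsilon_{il}<1/2$. Then (H1) and (H2) hold.

Moreover, almost surely the following is true. Let $D_i,D_l$ be a pair at distance at least $r_0$ from all other conductors, with $\varepsilon=\varepsilon_{il}$ small in terms of $n,\kappa_0,r_0$. Let $\Omega_s$ be the $s$-neighborhood of $D_i\cup D_l$. Then
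$$\limsup_{R\to\infty}\ \sup_u\ R\,\|\nabla u\|_{L^\infty(\Omega_{r_0/3})}\le\frac{C}{\varepsilon\rho_n(\varepsilon)}\,\|\nabla\Psi\|_{L^2(\Omega_{r_0})},$$
where $u$ runs over the solutions in $B_R$ with $|u|\le1$, and $C$ depends only on $n,\kappa_0,r_0$ and $\bar A$.
\end{thm}

Note that $\E|\nabla\Psi|^2=\operatorname{tr}\bar A$ here, so the last factor has bounded mean square over the medium.

The compactness method of \cite{AL} does not apply directly. Under first moments, solutions need not converge uniformly, since at every scale there may be thin conducting paths and nearly enclosed pockets on which they are far from their averages. We therefore measure the regularity of a point by resolvent averages of $\mu_\pm$ around it, and show that convergence is uniform on regular points. The main step is Proposition \ref{key}. It says that the irregular points at scale $R$ contribute only $o(1/R)$ to the gradient at the origin. The probability of being irregular need not be summable over dyadic scales, but the probability of passing from a regular point to an irregular one is. A concavity identity turns this into a summable bound for the gradient of the Green function.

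That identity is a localized form of the entropy method of \cite{BDKY}; see also \cite{DD}. The summability is a form of Doob's upcrossing inequality. The maximal ergodic theorem for the environment was used for kernel bounds in \cite{MO}, and Lemma \ref{exit} adapts the exponential estimates of Agmon \cite{Ag} and Takeda \cite{T}.

Section 1 contains the proofs of Theorem \ref{t1} and \ref{t2}. Section 2 shows that the moment in (H2) is optimal, and Section 3 treats convex conductors. Some elementary facts are collected in the Appendix.

\section{Proof of Theorem \ref{t1} and \ref{t2}}

We fix a realization in a set of full probability and a ball $B$ centered at $0$. Constants $C$ may depend on both, but not on any of the scales. Constants $C_n$ depend only on $n$.

We write $Lv=\phi$ in an open set $O$ if $v$ is admissible and $\int\Gamma(v,\varphi)=-\int\phi\varphi$ for all admissible $\varphi$ with compact support in $O$. Inequalities are tested with $\varphi\ge0$. Thus (\ref{eq}) reads $Lu=0$. Lipschitz functions of admissible functions are admissible. Hence the comparison principle, the chain rule and Caccioppoli's inequality hold as usual, with cut-off functions of the form $\zeta(\Xi)$. For this reason we often replace balls by the bounded open sets
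$$O_\rho(y):=\{z:\ |\Xi(z)-\Xi(y)|<\rho\}.$$
By the ergodic theorem, $\int_{B_\rho}\mu_+\le C\rho^n$ for $\rho\ge1$.

For $j\in\mathbb Z$ let
$$r_j:=2^j,\qquad\lambda_j:=4^{-j},\qquad S_j:=\lambda_j(\lambda_j-L)^{-1}.$$
On nonnegative functions, $S_j$ is defined by exhausting $\R^n$ with the sets $O_\rho(0)$ and imposing zero boundary values. It has a symmetric kernel $p_j(x,y)\ge0$. The function $p_j(\cdot,y)$ is the limit of $S_j\phi_\delta$ as $\delta\to0$, where $\phi_\delta=|B_\delta|^{-1}1_{B_\delta(y)}$. Whenever we test its equation, we do so for $S_j\phi_\delta$ and pass to the limit by Fatou's lemma.

The $S_j$ commute, and for $i<j$,
\begin{equation}\label{res}
S_j=4^{i-j}S_i+(1-4^{i-j})S_jS_i,\qquad S_i\le4^{j-i}S_j .
\end{equation}
In particular,
\begin{equation}\label{res2}
S_iS_j\le\tfrac43S_j\ \ (i<j),\qquad S_jS_j\le6S_{j+1},\qquad S_{j+1}=Q_jS_j,
\end{equation}
where $Q_j:=\frac14I+\frac34S_{j+1}$. If $k(x,y)\ge0$ is jointly stationary, then
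\begin{equation}\label{mt}
\E\int k(0,y)\,dy=\E\int k(x,0)\,dx .
\end{equation}
Hence $\E[\phi\,S_j\psi]=\E[\psi\,S_j\phi]$ for stationary $\phi,\psi\ge0$.

Let $e^\rho_{j,y}$ solve $\lambda_je-Le=0$ in $O=O_\rho(y)$, with $e=1$ outside $O$. Then $0\le e^\rho_{j,y}\le1$. By comparison, if $|z|\le A$ and $|\lambda_jz-Lz|\le\lambda_j\phi$ in $O$, then
\begin{equation}\label{comp}
|z|\le S_j(\phi1_O)+A\,e^\rho_{j,y}\quad\text{in }O.
\end{equation}
For example, $S_j1_{\R^n\setminus O}\le e^\rho_{j,y}$.

Define the stationary fields
$$f:=1+\mu_++\mu_-+\sum_i\Gamma(\Psi_i),\qquad U_j:=S_jf,\qquad H_j:=\sup_{i\le j}2^{i-j}U_i .$$
Then $\E f<\infty$. We regard $y$ as regular at scale $r_j$ when $H_j(y)$ is not large. By Lemma \ref{max} in the Appendix, $S_j1=1$ and $\sup_jU_j$ is locally bounded. Therefore
\begin{equation}\label{H}
1\le U_j\le H_j\le2^lH_{j+l}\ \ (l\ge0),\qquad S_jH_{j+1}\le C\ \text{ in }B\ \text{ for all }j .
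\end{equation}
The last bound follows from (\ref{res2}), after the supremum in $H_{j+1}$ is replaced by a sum.

For $x\in B$ let
$$d_j^x(y):=p_j(x,y)-p_j(0,y),\qquad N_j:=\sup_{x\in B}\,r_j\int|d_j^x|\,H_{j+1}^{2/3}\,dy,\qquad M_k:=\sup_{j\le k}N_j .$$
By (\ref{H}), $N_j\le Cr_j$, so each $M_k$ is finite. Our aim is to show that $M_k$ is bounded. This and the two theorems will follow from

\begin{prop}\label{step}
Let $R\to\infty$ along a sequence, and define $K$ by $r_K\le R<2r_K$. Suppose that $|v_R|\le1$ and $|Lv_R|\le2R^{-2}$ in $B_R$, and that $v_R(R\,\cdot)\to\bar v$ in $L^1_{loc}(B_1)$. Then $v_R(0)\to\bar v(0)$, and
$$\sup_{x\in B}\big|R\,(v_R(x)-v_R(0))-\nabla\bar v(0)\cdot\Psi(x)\big|=o(1)\,(1+M_K).$$
\end{prop}

By Lemma \ref{hom}, such a sequence $v_R$ always has a convergent subsequence, and $\|\bar v\|_{C^{1,1/2}(B_{3/4})}\le C(n,\bar A)$. We prove the proposition after estimating $p_j$ and $d^x_j$.

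\subsection{Estimate of $p_j$}

The first lemma shows that $p_j(y,\cdot)$ cannot concentrate when $y$ is regular.

\begin{lem}\label{spread}
For all $j$ and $y$,
\begin{equation}\label{Lq}
\int p_j(y,z)\big(r_j^np_j(y,z)\big)^{1/n}dz\le C_nU_j(y).
\end{equation}
Consequently, for $0\le\phi\le1$,
\begin{equation}\label{Lq2}
S_j\phi(y)\le C_nU_j(y)\Big(r_j^{-n}\int\phi^2\Big)^{1/(n+1)} .
\end{equation}
\end{lem}
\emph{Proof}: Let $p=p_j(y,\cdot)$, $\ell>0$ and $\tau=\min\{(p-\ell)_+,\ell\}$. Testing the equation of $p$ with $\tau$ gives $\int\Gamma(\tau)\le\lambda_j\ell$. By the Sobolev inequality in $W^{1,1}$,
$$\ell\,|\{p>2\ell\}|^{\frac{n-1}n}\le C_n\int|\nabla\tau|\le C_n\Big(\lambda_j\ell\int_{\{p>\ell\}}\mu_-\Big)^{1/2}\le C_nr_j^{-1}U_j(y)^{1/2}.$$
Since $U_j\ge1$, we get $|\{r_j^np>2t\}|\le C_nr_j^nU_j(y)\,t^{-n/(n-1)}$. Summing over dyadic $t\ge1$ and using $\int p=1$ gives (\ref{Lq}). H\"older's inequality then gives (\ref{Lq2}).\done

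The second lemma shows that $p_j(y,\cdot)$ cannot escape. It is important that the exponent $7/4$ exceeds $1$.

\begin{lem}\label{exit}
If $\Lambda\ge1$ and $\int_{O_\rho(y)}\mu_+\le\Lambda\rho^n$, then
$$e^\rho_{j,y}(y)\le C_n\Lambda\,H_j(y)\,(r_j/\rho)^{7/4}.$$
\end{lem}
\emph{Proof}: We may assume $r_j\le\rho$. For $i\le j$ define radii by $\rho_j=\rho$ and
$$\rho_i-\rho_{i-1}=\delta_i:=\frac{\rho}{4(j-i+1)^2}.$$
Then $\rho_i>\rho/2$. Write $O_i=O_{\rho_i}(y)$ and $e_i=e^{\rho_i}_{i,y}$. In $O_{i-1}$ we have $\lambda_{i-1}e_i-Le_i\le\lambda_{i-1}e_i$, so
\begin{equation}\label{e1}
e_i\le e_{i-1}+S_{i-1}(e_i1_{O_{i-1}}).
\end{equation}

Let $s=\rho/r_i\ge2^{j-i}$ and $\beta=s^{1/8}/\delta_i$. Then
$$\beta^2r_i^2=16(j-i+1)^4s^{-7/4}\le C_n .$$
Let $e'$ solve $(\lambda_i+\beta^2\mu_+)e'-Le'=0$ in $O_i$, with $e'=1$ outside. Since $(\lambda_i-L)(e_i-e')=\beta^2\mu_+e'\le\beta^2f$,
\begin{equation}\label{e2}
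e_i\le\beta^2r_i^2U_i+e' .
\end{equation}

Test the equation of $e'$ with $\phi^2e'$, where
$$\phi=\Big(\exp\big(\tfrac\beta2(\rho_i-|\Xi-\Xi(y)|)\big)-1\Big)_+ .$$
We have $\Gamma(\phi)\le\frac12\beta^2\mu_+(\phi^2+1)1_{O_i}$, and
$$\int(\lambda_i+\beta^2\mu_+)\phi^2e'^2\le\int\Gamma(\phi)\,e'^2 .$$
Hence $\lambda_i\int\phi^2e'^2\le\beta^2\Lambda\rho^n$. On $O_{i-1}$ we have $\phi\ge\exp(s^{1/8}/2)-1$, so
$$r_{i-1}^{-n}\int_{O_{i-1}}e'^2\le C_n\Lambda s^n\exp(-s^{1/8}).$$
By (\ref{Lq2}), $S_{i-1}(e'1_{O_{i-1}})(y)\le C_n\Lambda U_{i-1}(y)s^{-7/4}$. Combining this with (\ref{e1}), (\ref{e2}) and $S_{i-1}U_i\le\frac43U_i$, we obtain
$$e_i(y)-e_{i-1}(y)\le C_n\Lambda\,(j-i+1)^4\,2^{j-i}H_j(y)\cdot2^{-\frac74(j-i)}(r_j/\rho)^{7/4}.$$
By (\ref{small}) in the Appendix, $e_i(y)\le e^{\rho/2}_{i,y}(y)\to0$ as $i\to-\infty$. Summation over $i\le j$ proves the lemma.\done

\subsection{Estimate of $d_j^x$ on the irregular set}

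\begin{prop}\label{key}
Almost surely there is a finite $h_0\ge\sup_jH_j(0)$ such that
$$\lim_{j\to\infty}\ \sup_{x\in B}\ r_j\int_{\{H_{j+1}>h_0\}}|d_j^x|\,H_{j+1}^{2/3}\,dy=0 .$$
\end{prop}

Let $h_1\ge1$ and $h\ge2h_1$ be powers of $2$, for the moment deterministic. Put
$$g_j:=1_{\{U_{j+2}\le h_1\}},\qquad\eta_j:=S_jg_j,\qquad E_{j,h}:=\{H_{j+1}>h\}.$$
We first show that transitions from regular to irregular points are summable over the scales.

\begin{lem}\label{up}
$\displaystyle\sum_{j\ge0}\E\big[\eta_j1_{E_{j,h}}\big]\le C_n\,\E f/h$.
\end{lem}
\emph{Proof}: The set $E_{j,h}$ is the union over $i\ge1$ of the sets $\{U_{j+2-i}>2^{i-1}h\}$. Fix $i$, and let $t=2^{i-1}h$, $\Phi(z)=(z-t/2)_+$ and $J=j+2$.

By (\ref{res}), $U_J=QU_{J-i}$, where $Q=4^{-i}I+(1-4^{-i})S_J$ preserves positivity, constants and expectations. By Jensen's inequality, $Q\Phi(U_{J-i})-\Phi(U_J)\ge0$. Where $g_j=1$ we have $\Phi(U_J)=0$. Thus
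$$Q\Phi(U_{J-i})-\Phi(U_J)\ge\frac{3t}8\,g_j\,S_J1_{\{U_{J-i}>t\}}.$$
Take expectations and sum over $j\ge0$. The left side telescopes, and its sum is at most $i\,\E f$. Since $S_j\le16S_J$ and $S_j$ is symmetric,
$$\sum_{j\ge0}\E\big[\eta_j1_{\{U_{j+2-i}>t\}}\big]\le C_n\,i\,2^{-i}\,\E f/h .$$
Now sum over $i$.\done

Next we convert this into a bound for the gradient of the kernel. Let
$$\Theta_j(t):=(r_j^nt)^{\gamma}+(r_j^nt)^{-\gamma},\qquad\gamma:=\frac1{20n}.$$

\begin{lem}\label{conc}
Let $0\le g\le1$, $\eta=S_jg$ and $p=p_j(\cdot,y)$. Then
$$r_j^2\int\eta\,\frac{\Gamma(p)}{p\,\Theta_j(p)}\,dx\le C_n\,\eta(y).$$
\end{lem}
\emph{Proof}: By monotone convergence we may assume that $g$ has compact support. Let $F(0)=0$ and $F'(t)=\int_t^\infty ds/(s\Theta_j(s))$. Then $F$ is concave and $0\le tF'(t)\le F(t)\le C_nt$. These properties persist if $F''$ is cut off near $0$, so we may compute as if $F''$ were bounded.

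Take $p=S_j\phi_\delta$. Test the equation of $p$ with $\eta F'(p)$, and that of $\eta$ with $F(p)$:
\begin{gather*}
\lambda_j\int\eta\,pF'(p)+\int\eta F''(p)\Gamma(p)+\int F'(p)\Gamma(p,\eta)=\lambda_j\int\phi_\delta\,\eta F'(p)\ge0,\\
\lambda_j\int\eta F(p)+\int F'(p)\Gamma(p,\eta)=\lambda_j\int gF(p).
\end{gather*}
Subtracting, we find
$$\int\eta\,|F''(p)|\,\Gamma(p)\le\lambda_j\int gF(p)\le C_n\lambda_j\int gp=C_n\lambda_j\int\phi_\delta\,\eta .$$
Let $\delta\to0$.\done

\noindent\emph{Proof of Proposition \ref{key}}: Step 1. Consider the stationary field
$$I_{j,h}(x):=r_j^2\,\eta_j(x)\int_{E_{j,h}}\frac{\Gamma(p_j(\cdot,y))(x)}{p_j(x,y)\,\Theta_j(p_j(x,y))}\,dy .$$
By (\ref{mt}) and Lemma \ref{conc}, $\E I_{j,h}\le C_n\E[\eta_j1_{E_{j,h}}]$. By Lemma \ref{up},
$$\sum_h\sum_{j\ge0}h^{9/10}\,\E I_{j,h}<\infty,$$
where $h\ge2h_1$ runs over powers of $2$. Therefore, almost surely, for every ball $B'$ and each of the countably many values of $h_1$,
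\begin{equation}\label{iota}
\iota_j:=\sup_h\ h^{9/10}\int_{B'}I_{j,h}\,dx\longrightarrow0\qquad\text{as }j\to\infty .
\end{equation}

Step 2. Write $p^0=p_j(0,\cdot)$. We claim that for $j\ge0$,
\begin{equation}\label{theta}
\int_{E_{j,h}}p^0\le\frac Ch,\qquad\int_{E_{j,h}}p^0\,\Theta_j(p^0)\le Ch^{-9/10}.
\end{equation}
The first inequality follows from (\ref{H}). By H\"older's inequality, the second follows from the first once we know that
$$\int p^0\big[(r_j^np^0)^{1/(2n)}+(r_j^np^0)^{-1/(2n)}\big]\le C.$$
The first term is bounded by (\ref{Lq}). For the second, Lemma \ref{exit} shows that $p^0$ has mass at most $C2^{-7l/4}$ in $\{2^lr_j\le|y|<2^{l+1}r_j\}$. By H\"older's inequality this shell contributes at most $C2^{-21l/16}2^{l/2}$, which is summable over $l\ge0$. The ball $B_{r_j}$ contributes at most $C$.

Step 3. Choose balls $B\subset B'\subset B''$ so that the local estimate (\ref{lip}) holds for $(B,B')$ and the Harnack inequality (\ref{har}) holds for $(B',B'')$. Choose $h_1\ge3\sup_{B''}\sup_jU_j$, and let $h_0=2h_1$. By (\ref{res2}),
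$$\eta_j\ge1-h_1^{-1}S_jU_{j+2}\ge\tfrac12\quad\text{in }B'.$$

Let $y\in E_{j,h}$ and $j\ge0$. Then $y$ lies neither in $\overline{B''}$ nor in the closure of a conductor meeting it. So $p=p_j(\cdot,y)$ solves $\lambda_jp-Lp=0$ in $B''$. By (\ref{har}), $p$ is comparable to $p^0(y)$ in $B'$. By (\ref{lip}), for $x\in B$,
$$|d_j^x(y)|\le C\big(p^0\Theta_j(p^0)\big)^{1/2}(y)\Big(\int_{B'}\eta_j\frac{\Gamma(p)}{p\,\Theta_j(p)}\Big)^{1/2}+C\lambda_jp^0(y).$$
Integrate over $E_{j,h}$, and use the Cauchy--Schwarz inequality, (\ref{iota}) and (\ref{theta}). This gives
$$r_j\int_{E_{j,h}}|d_j^x|\,dy\le C\big(\iota_j^{1/2}+r_j^{-1}\big)h^{-9/10}.$$
We multiply by $h^{2/3}$ and sum over $h=h_0,2h_0,4h_0,\dots$. The proposition follows.\done

\subsection{Estimate of $d_j^x$ at large distances}

\begin{lem}\label{tail}
There is a finite $\rho_*$ such that for $\rho\ge\rho_*$, $k\in\mathbb Z$ and $x\in B$,
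$$\int_{\{|y|>\rho\}}|d_k^x|\,dy\le C\Big(\frac{r_k}\rho\Big)^{7/6}\frac{M_k}{r_k}.$$
\end{lem}
\emph{Proof}: By (H2) it suffices to estimate the integral over $\{|\Xi|>\rho\}$ for large $\rho$. Let $\rho_k=\rho$ and, for $j<k$,
$$\rho_{j+1}-\rho_j=\delta_j:=\frac{\rho}{4(k-j)^2},$$
so that $\rho_j>\rho/2$. Put $T_j=\int_{\{|\Xi|>\rho_j\}}|d_j^x|$ for $j\le k$. Since $d^x_{j+1}=Q_jd^x_j$ and $Q_j$ is symmetric,
$$T_{j+1}\le T_j+\int_{\{|\Xi|\le\rho_j\}}|d_j^x(y)|\,e^{\delta_j}_{j+1,y}(y)\,dy .$$
For these $y$ we have $O_{\delta_j}(y)\subset B_{2\rho}$, so Lemma \ref{exit} applies with $\Lambda=C(\rho/\delta_j)^n$. As $e\le e^{2/3}$ for $0\le e\le1$,
$$T_{j+1}-T_j\le C(k-j)^{2n+4}\Big(\frac{r_j}\rho\Big)^{7/6}\frac{N_j}{r_j}.$$
If $\rho>2\sup_B|\Xi|$, then $T_j\to0$ as $j\to-\infty$ by (\ref{comp}) and (\ref{small}). Summation over $j<k$ proves the lemma.\done

\noindent\emph{Proof of Proposition \ref{step}}: Let $T\in C_c^\infty(\R^n;\R^n)$ satisfy $T(z)=z$ for $|z|\le1$. Define
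$$w:=v_R1_{B_R}-\bar v(0)-\nabla\bar v(0)\cdot T(\Psi/R).$$
Then $|w|\le C$. By Lemma \ref{hom}, $w(R\,\cdot)$ converges in $L^2(B_{3/4})$ to
$$\bar w(z)=\bar v(z)-\bar v(0)-\nabla\bar v(0)\cdot z,\qquad|\bar w(z)|\le C|z|^{3/2}.$$

Step 1. For large $R$, $j\le K$ and $|y|\le R/2$ we have
\begin{equation}\label{inc}
|S_{j+1}w-w|(y)\le C\,H_{j+1}(y)^{2/3}\,(r_j/R)^{7/6}.
\end{equation}
Indeed, $z=S_{j+1}(v_R1_{B_R})-v_R$ satisfies $|z|\le2$ and $\lambda_{j+1}z-Lz=Lv_R$ in $O_{R/4}(y)\Subset B_R$. By (\ref{comp}) and Lemma \ref{exit},
$$|z(y)|\le C(r_j/R)^2+CH_{j+1}(y)(r_j/R)^{7/4}.$$
By the chain rule, $|L\,T(\Psi/R)|\le CR^{-2}f$ in $\R^n$. Apply (\ref{comp}) in $O_\rho(y)$ and let $\rho\to\infty$, using Lemma \ref{exit}. This gives
$$|S_{j+1}T(\Psi/R)-T(\Psi/R)|\le C(r_j/R)^2U_{j+1}.$$
So the left side of (\ref{inc}) is at most $C\min\{1,H_{j+1}(y)(r_j/R)^{7/4}\}$, and (\ref{inc}) follows.

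Step 2. Fix an integer $m\ge1$ and let $k=K-m$. We claim that
\begin{equation}\label{reg}
|w(y)|\le C(|y|/R)^{3/2}+o(1)\qquad\text{if }|y|\le R/2\text{ and }H_{k+1}(y)\le h_0 .
\end{equation}
Here $o(1)$ is uniform in $y$, and $C$ does not depend on $m$.

Let $0<\delta<1/8$, $l\ge1$ and $j=k-l$. By (\ref{H}), $H_{j+1}(y)\le2^lh_0$. So (\ref{inc}) gives
$$|w(y)-S_{j+1}w(y)|\le C2^{-l/2}.$$
For large $R$ the set $O=O_{\delta R}(y)$ lies in $B_{2\delta R}(y)$. By Lemma \ref{exit},
$$S_{j+1}1_{\R^n\setminus O}(y)\le C\delta^{-n-2}2^{-3l/4}.$$
By (\ref{Lq2}), $S_{j+1}\big(|w-\bar w(\cdot/R)|1_O\big)(y)\to0$ uniformly in $y$, for fixed $l$ and $m$. Altogether,
$$|w(y)|\le C(|y|/R+2\delta)^{3/2}+C\delta^{-n-2}2^{-l/2}+o(1).$$
Taking first $\delta$ small and then $l$ large proves (\ref{reg}). At $y=0$ it gives $v_R(0)\to\bar v(0)$.

Step 3. Let $x\in B$. By (\ref{inc}), $\int d_j^xw\to w(x)-w(0)$ as $j\to-\infty$. Since $d_{j+1}^x=Q_jd_j^x$,
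\begin{equation}\label{tel}
w(x)-w(0)=\int d_k^x\,w-\frac34\sum_{j<k}\int d_j^x\,(S_{j+1}w-w).
\end{equation}
In the sum we use (\ref{inc}) for $|y|\le R/2$ and Lemma \ref{tail} for $|y|>R/2$. Its absolute value is at most
$$C\sum_{j<k}\Big(\frac{r_j}R\Big)^{7/6}\frac{M_K}{r_j}\le C\,2^{-m/6}\,\frac{M_K}R .$$

For the first term of (\ref{tel}), the bounds (\ref{reg}) and $|w|\le C$ give
$$\Big|\int d_k^xw\Big|\le C\int|d_k^x|\min\Big\{1,\frac{|y|}R\Big\}^{3/2}+o(1)\frac{M_K}{r_k}+C\int_{\{H_{k+1}>h_0\}}|d_k^x| .$$
The last integral is $o(1)/r_k$ by Proposition \ref{key}. We split the first integral into $B_{r_k}$, the dyadic shells up to radius $r_K$, and the exterior of $B_{r_K}$. By Lemma \ref{tail} it is at most
$$C\sum_{i=0}^m2^{\frac32(i-m)}2^{-\frac76i}\,\frac{M_K}{r_k}\le C\,2^{-m/6}\,\frac{M_K}R .$$
Hence, uniformly in $x\in B$,
$$R\,|w(x)-w(0)|\le C2^{-m/6}M_K+2^m\,o(1)(1+M_K).$$
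For large $R$ the left side is the quantity to be estimated. Since $m$ is arbitrary, the proof is complete.\done

\noindent\emph{Proof of Theorem \ref{t1}--\ref{t2}}: If $|\phi|\le1$, then $v=S_K\phi$ satisfies $|v|\le1$, $|Lv|\le2r_K^{-2}$ and $v(x)-v(0)=\int d_K^x\phi$. Take $\phi=\operatorname{sign}d_K^x$. By Proposition \ref{step}, applied along subsequences,
$$\sup_{x\in B}\,r_K\int|d_K^x|\le C+o(1)(1+M_K)\qquad\text{as }K\to\infty .$$
Together with Proposition \ref{key}, this gives $N_K\le C+\frac12M_K$ for all large $K$. Since each $M_K$ is finite, $\sup_KM_K<\infty$.

Now let $u_R$ be as in Theorem \ref{t2}(1). By Lemma \ref{hom} and Proposition \ref{step}, $u_R(0)\to\bar u(0)$, and the solutions
$$R\,(u_R-u_R(0))-\nabla\bar u(0)\cdot\Psi$$
tend to $0$ uniformly in $B$. The ball $B$ is arbitrary, so (\ref{lip}) gives (\ref{limit}). If Theorem \ref{t1} were false, there would be such a sequence with $R\|\nabla u_R\|_{L^\infty(B_r)}\to\infty$, contradicting (\ref{limit}). Statement (3) follows by applying (1) to a constant multiple of $u/R$.

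In (2), $|u_R|\le\sup|\varphi|$, and comparison with $\varphi(\Xi/R)$ gives $\int\Gamma(u_R)\le CR^{n-2}$. By (H1) and the ergodic theorem, the gradients of $u_R(R\,\cdot)$ are bounded in $L^1$ and equi-integrable, and any weak limit of them lies in $L^2$. So any limit $\bar u$ of $u_R(R\,\cdot)$ lies in $H^1(\R^n)$ and equals $\varphi$ outside $\Omega$. By Lemma \ref{hom} it solves the homogenized Dirichlet problem, so it is unique. We conclude by applying (1) in a ball contained in $\Omega$.\done

\section{Optimality of the moment condition}

\begin{prop}
For every $q<1$ there is a stationary ergodic medium with $D=\emptyset$, $a\ge I$ and $\E|a|^q<\infty$ for which (\ref{main}) fails almost surely.
\end{prop}
\emph{Proof}: Fix $p\in(0,1)$ with $p>q$. Let $b(x_1)$ take independent constant values on the cells of a uniformly shifted unit lattice, with $\mathbb P(b>t)=t^{-p}$ for $t\ge1$. Let $a=\operatorname{diag}(1,b(x_1),1,\dots,1)$.

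Fix an integer $N\ge3$, and let $R=Nr$ with $r$ a large integer. Choose $m_r=c\,r^{1/p}\ge R$, with $c$ depending on $N$, so that $\int_{-R}^Rb\le m_r$ with probability at least $1/2$. Put $\kappa=16Nm_r$. Consider the event that there are cells $I_\pm\subset\pm[r,2r]$ with
\begin{equation}\label{event}
\kappa\le b\le2\kappa\ \text{ on }I_\pm,\qquad\int_{[-R,R]\setminus(I_+\cup I_-)}b\le m_r .
\end{equation}
There are about $r^2$ choices of the two cells. They give disjoint events, each of probability at least a constant times $\kappa^{-2p}$. So (\ref{event}) has probability bounded below independently of $r$. By the zero--one law, almost surely it holds for arbitrarily large $r$, with $2m_r$ in place of $m_r$ in the last inequality.

For such $r$, let $w$ be the first nonconstant eigenfunction of
$$-w''=k^2bw,\qquad w'(\pm R)=0 .$$
It is monotone and changes sign. We normalize it by $w(R)-w(-R)=1$, so that $|w|\le1$. The test function $\max\{-1,\min\{1,x_1/r\}\}$ gives $k^2\le1/(r\kappa)\le R^{-2}$.

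It follows that $|w'|\le5/r$. Moreover, $w'$ oscillates by at most $2k^2m_r\le1/(8R)$ on each of the three components of $[-R,R]\setminus(I_+\cup I_-)$. So $w$ increases by at most $1/4$ on the two outer components together, and by at most $10/r\le1/4$ on $I_+\cup I_-$. It therefore increases by at least $1/2$ on the middle component, whose length is at most $4r$. Thus
$$w'(0)\ge\frac1{8r}-\frac1{8R}=\frac{N-1}{8R}.$$
The function $u=w(x_1)\cosh(kx_2)$ solves (\ref{eq}) in $B_R$, with $|u|\le\cosh1$ and $R|\nabla u(0)|\ge(N-1)/8$. Since $N$ is arbitrary, (\ref{main}) fails.\done

\section{Proof of Theorem \ref{t3}}

Condition (H1) is trivial. To verify (H2), let
$$s_i=\dist(\cdot,D_i),\qquad t_i=\min\{1,\dist(\cdot,D\setminus D_i)\},\qquad\theta_i=\frac{t_i}{s_i+t_i}\,(1-4s_i)_+ .$$
Then $\theta_i=1$ on $D_i$, $\theta_i=0$ on the other conductors, and $|\nabla\theta_i|\le C/(s_i+t_i)$.

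Let $x'$ be the tangential variable in the gap between $D_i$ and $D_l$. There, both $s_i+s_l$ and the width of the gap are comparable to $\varepsilon_{il}+|x'|^2$. As in \cite[Section 1.2]{BLY},
$$\int|\nabla\theta_i|^2\le C+C\sum_l\int_{|x'|<1}\frac{dx'}{\varepsilon_{il}+|x'|^2}\le C+C\sum_l\rho_n(\varepsilon_{il}),$$
the sums being over $l\neq i$ with $\varepsilon_{il}<1/2$. Let $z_i$ be the centroid of $D_i$, and set
$$\Xi(x)=x+\sum_i(z_i-x)\,\theta_i(x).$$
The supports of the $\theta_i$ have bounded diameters and bounded overlap. Hence $\Xi(x)-x$ is stationary and bounded, $\Xi=z_i$ on $D_i$, and $\E\mu_+<\infty$ by (\ref{gap}).

By Theorem \ref{t2}(1), the upper limit in Theorem \ref{t3} is at most
$$C(n,\bar A)\,\|\nabla\Psi\|_{L^\infty(\Omega_{r_0/3})}.$$
For $s\ge r_0/3$ and small $\varepsilon$, the sets $\Omega_s$ are uniformly star-shaped about the midpoint of the gap. So there is a domain $\Omega'$ between $\Omega_{r_0/3}$ and $\Omega_{2r_0/3}$ whose $C^{2,\alpha}$ character is controlled by $n$, $\kappa_0$ and $r_0$.

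In $\Omega'$, each component of $\Psi$ solves the perfect conductivity problem with two inclusions. Theorem 0.1 of \cite{BLY} states that the gradient of such a solution is bounded by $C(\varepsilon\rho_n(\varepsilon))^{-1}$ times the $C^2$ norm of its boundary values. Let $c$ be the mean of $\Psi$ over $\Omega_{r_0}$. Interior estimates for harmonic functions and the Poincar\'e inequality give
$$\|\Psi-c\|_{C^2(\partial\Omega')}\le C\|\nabla\Psi\|_{L^2(\Omega_{r_0})},$$
which proves the theorem.\done

\section{Appendix}
{\large\bf Some elementary results for the random conductivity problem}

\medskip
We begin with local estimates, whose constants depend on the realization. For every ball $B$ there are a larger ball $B'$ and a constant $C$ such that, for $0\le\lambda\le1$,
\begin{align}
\sup_Bv&\le C\big(\inf_Bv+\|\lambda v-Lv\|_{L^\infty(B')}\big)\qquad\text{if }v\ge0\text{ in }B',\label{har}\\
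\|\nabla v\|_{L^\infty(B)}&\le C\big(\|\nabla v\|_{L^2(B')}+\|Lv\|_{L^\infty(B')}\big).\label{lip}
\end{align}
By Caccioppoli's inequality, $\|\nabla v\|_{L^2(B')}$ may be replaced by $\|v\|_{L^\infty(B')}$ after $B'$ is enlarged.

To see this, note that on bounded sets $a$ is uniformly elliptic and $\Xi$ is Lipschitz. Moser's iteration and the lemma of Bombieri and Giusti \cite{BG} use only test functions of the form $\zeta(\Xi)^2F(v)$, which are admissible. They give local boundedness of subsolutions and (\ref{har}). Since $v$ is constant on each conductor, (\ref{lip}) then follows from the Schauder estimates for Dirichlet and transmission problems.

The function $e=e^\rho_{j,y}$ satisfies $\lambda_j\int\phi^2e^2\le\int\Gamma(\phi)e^2$ for admissible cut-off functions $\phi$ in $O_\rho(y)$. Using this twice, and then local boundedness, we get for fixed $y$ and $\rho$
\begin{equation}\label{small}
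\sup_{O_{\rho/4}(y)}e^\rho_{j,y}\le C4^j\qquad\text{for all }j .
\end{equation}

\begin{lem}
The harmonic coordinates $\Psi$ exist, and $\bar A$ is finite and positive definite.
\end{lem}
\emph{Proof}: Let $\mathcal V$ be the space of stationary curl-free fields $F$ that vanish in $D$ and satisfy $\E F=0$ and $\|F\|^2:=\E[aF\cdot F]<\infty$. It is a Hilbert space, since $\E|F|\le(\E\mu_-)^{1/2}\|F\|$. By (H2) and the ergodic theorem, $\E\nabla\Xi=I$. Let $\nabla\Psi_i$ be the component of $\nabla\Xi_i$ orthogonal to $\mathcal V$. Then $\E\nabla\Psi=I$, $\bar A$ is finite, and $|\xi|^2\le(\E\mu_-)\,\bar A\xi\cdot\xi$.

Let $\varphi$ be a random admissible function supported in a fixed ball, with $\int(|\varphi|+\Gamma(\varphi))\le1$. Integrating the translates of $\varphi$, each taken for the correspondingly translated medium, gives a stationary function whose gradient lies in $\mathcal V$. By (\ref{mt}), $\E\int\Gamma(\Psi_i,\varphi)=0$. Now take for $\varphi$ a small positive random multiple of the orthogonal projection of $\Psi_i$, in energy, onto the admissible $H^1_0$ functions of the ball. The projection must vanish, so $L\Psi_i=0$. By (\ref{lip}), $\Psi$ is locally Lipschitz, and we normalize $\Psi(0)=0$.\done

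\begin{lem}\label{max}
Almost surely, $S_j1=1$ for all $j$, and $\sup_{j\in\mathbb Z}U_j$ is locally bounded.
\end{lem}
\emph{Proof}: The stationary field $z=1-S_j1$ is bounded and solves $Lz=\lambda_jz$. Caccioppoli's inequality gives $\lambda_j\int_{B_\rho}z^2\le C\rho^{n-2}$ for large $\rho$. By the ergodic theorem, $z=0$.

Thus $S_0$ acts on stationary fields as a positive operator that preserves constants and expectations. For such operators, Hopf's maximal ergodic theorem \cite{K} states that
$$\sup_{N\ge1}\frac1N\sum_{k=1}^NS_0^kf<\infty\quad\text{almost surely, if }\E f<\infty .$$
By (\ref{res}), $S_j=\lambda_j\sum_{k\ge1}(1-\lambda_j)^{k-1}S_0^k$ for $j\ge0$, which is a convex combination of these means. Hence $\sup_{j\ge0}U_j$ is finite almost everywhere. Since $f$ is locally bounded, (\ref{har}) shows that this supremum is locally bounded.

For $j<0$ we have $U_j\le\lambda_jU_0$. With $O=O_\rho(0)$, (\ref{comp}) and (\ref{small}) give $U_j\le\sup_Of+C\sup_OU_0$ in $O_{\rho/4}(0)$. Here $\rho$ is arbitrary.\done

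The last lemma is qualitative homogenization, proved by oscillating test functions; compare \cite{JKO}.

\begin{lem}\label{hom}
Almost surely, $\Psi(R\,\cdot)/R$ converges to the identity in $L^1_{loc}(\R^n)$, and the following holds. Let $\Omega$ be a bounded open set, $\theta\geq 0$, and $R\to\infty$ along a sequence. If $|v_R|\le1$ and $|Lv_R|\le\theta R^{-2}$ in $R\Omega$, then a subsequence of $v_R(R\,\cdot)$ converges in $L^1_{loc}(\Omega)$ to a function $\bar v$ with $|\dv(\bar A\nabla\bar v)|\le\theta$.
\end{lem}
\emph{Proof}: By the ergodic theorem, $\phi(R\,\cdot)\to\E\phi$ weakly in $L^1_{loc}$ for each of the stationary fields $\phi=\mu_\pm$, $\nabla\Psi$, $\Gamma(\Psi_i,\Psi_l)$. In particular these families are equi-integrable.

Let $c_R$ be the mean of $\Psi$ over $B_R$. By Rellich's theorem, $(\Psi(R\,\cdot)-c_R)/R$ converges to the identity in $L^1_{loc}$. Hence $c_{2R}-c_R=o(R)$, so $c_R=o(R)$. This proves the first claim.

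We now pass to the variable $x/R$, keeping the names $v$, $\Psi$, $\Xi$, $\Gamma$, $L$ for the rescaled objects. Caccioppoli's inequality bounds $\Gamma(v)$ in $L^1_{loc}(\Omega)$. By (H1), $\nabla v$ is also bounded in $L^1_{loc}(\Omega)$, so a subsequence of $v$ converges.

Let $\varphi,\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ near the support of $\varphi$. Put $\Phi=\varphi(\Psi)$ and $Z=\zeta(\Xi)$. Then $L\Phi=\sum\Gamma(\Psi_i,\Psi_l)\,\partial_{il}\varphi(\Psi)$, and
$$\int Zv\,L\Phi=\int Z\Phi\,Lv+\int\big(\Phi\,\Gamma(v,Z)-v\,\Gamma(\Phi,Z)\big).$$
On the set where $\nabla\zeta(\Xi)\ne0$, the bounded functions $\varphi(\Psi)$ and $\nabla\varphi(\Psi)$ tend to $0$ in measure. By the Cauchy--Schwarz inequality and equi-integrability, the last integral tends to $0$.

The functions $Zv\,\partial_{il}\varphi(\Psi)$ are bounded and converge in measure, so the left side tends to $\int\bar v\dv(\bar A\nabla\varphi)$. Therefore
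$$\Big|\int\bar v\dv(\bar A\nabla\varphi)\Big|\le\theta\int|\varphi|,$$
which is the assertion.\done

\end{document}
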